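\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm,top=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\e}{\epsilon}
\newcommand{\vp}{\varphi}
\newcommand{\bo}{\overline\omega}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[The continuity method on Fano fibrations]{Smooth and Gromov--Hausdorff convergence of the continuity method on Fano fibrations}
\author{Claude}
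\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of La Nave and Tian on finite-time singularities of their continuity method, for compact K\"ahler manifolds and arbitrary initial metrics. The metrics converge smoothly away from the singular fibers of the associated Fano fibration, and in the Gromov--Hausdorff topology to a metric space homeomorphic to its base. We also find the order of convergence. In the collapsing case the Gromov--Hausdorff distance to the limit lies between constant multiples of $\sqrt{T-t}$ and $\sqrt{T-t}\,\log^2(T-t)$, and it need not be $O(\sqrt{T-t})$.
\end{abstract}
\maketitle

\section{Motivation and main result}

The continuity method of La Nave and Tian \cite{LT} (see also Rubinstein \cite{Ru}) is an elliptic counterpart of the K\"ahler--Ricci flow, designed to realize the minimal model program by K\"ahler metrics. On a compact K\"ahler manifold $(X,\omega_0)$ of dimension $n$ it is the family of equations
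\begin{equation}\label{lt}
\omega(t)=\omega_0-t\Ric(\omega(t)).
\end{equation}
By \cite[Theorem 1.1]{LT} there is a unique solution for
$$0\le t<T=\sup\{t>0\mid[\omega_0]-2\pi tc_1(X)\text{ is K\"ahler}\}.$$
We assume $T<\infty$ and scale so that $T=1$. There is then a surjective holomorphic map with connected fibers onto a normal compact K\"ahler space $(Y,\chi)$ such that
\begin{equation}\label{fib}
f:X\to Y,\qquad[\omega_0]-2\pi c_1(X)=f^*[\chi].
\end{equation}
For rational $[\omega_0]$ this is the classical base-point-free theorem, and in general it is its transcendental version, due to Hacon and Xie \cite[Theorem 1.4]{HX}. We use only the existence of $f$. Let $k=\dim Y$, and let $S\subset Y$ consist of the singular points of $Y$ and the critical values of $f$. Put $Y^\circ=Y\setminus S$, $X^\circ=f^{-1}(Y^\circ)$ and $X_y=f^{-1}(y)$.

La Nave and Tian \cite[Conjecture 4.1]{LT} predicted that $(X,\omega(t))$ converges in the Gromov--Hausdorff topology to a metric on $Y$, that this metric is K\"ahler off a subvariety, and that the convergence there holds in a stronger topology, possibly the smooth one. The known results depend on $k$.
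\begin{itemize}
\item[(1)] $k=0$. Then $X$ is Fano and $(1-t)^{-1}\omega(t)$ converges smoothly, by Yau's theorem \cite{Y}.
\item[(2)] $k=n$. For rational $[\omega_0]$ the conjecture was proved in \cite{LT,LTZ}.
\item[(3)] $1\le k\le n-1$. The volume collapses and the smooth fibers are Fano manifolds. For rational $[\omega_0]$, Y.~Zhang and Z.~Zhang \cite{ZZ} constructed a limit $\omega_Y$ and proved convergence as currents and in $C^0_{loc}(X^\circ)$. This gives Gromov--Hausdorff convergence when $S=\emptyset$. Y.~Zhang \cite{Z} relaxed the rationality assumption and proved Gromov--Hausdorff convergence for $k=1$. The diameter is bounded, by Fu, Guo and Song \cite{FGS}.
\end{itemize}

We prove the conjecture in all the remaining cases, with a rate. Write $d_t$ for the distance of $\omega(t)$. For $y\in Y^\circ$ let $\bo_y\in2\pi c_1(X_y)$ be the K\"ahler metric with $\Ric(\bo_y)=\omega_0|_{X_y}$.

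\begin{thm}\label{t1}
Let $(X,\omega_0)$ be a compact K\"ahler manifold with $T=1$, and suppose $1\le k\le n$ in \eqref{fib}. There is a closed positive current $\omega_Y\in[\chi]$ with bounded potentials, which is a smooth K\"ahler metric on $Y^\circ$, such that $\omega(t)\to f^*\omega_Y$ as currents and the following hold for $t$ close to $1$.
\begin{itemize}
\item[(i)] For every compact $K\subset Y^\circ$ and every $j\ge0$,
$$\|\omega(t)-f^*\omega_Y\|_{C^j(f^{-1}(K),\omega_0)}+\sup_{y\in K}\Big\|\frac{\omega(t)|_{X_y}}{1-t}-\bo_y\Big\|_{C^j(X_y,\omega_0)}\le C_{K,j}(1-t)\log^2(1-t).$$
\item[(ii)] The identity of $Y^\circ$ extends to a homeomorphism from the metric completion of $(Y^\circ,\omega_Y)$ onto $Y$. If $d_Y$ is the resulting distance on $Y$, then $d_t(x,x')\to d_Y(f(x),f(x'))$ uniformly on $X\times X$.
\item[(iii)] $d_{GH}\big((X,d_t),(Y,d_Y)\big)\le C\sqrt{1-t}\,\log^2(1-t)$.
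\end{itemize}
\end{thm}

In the collapsing case the exponent $1/2$ in (iii) is optimal.

\begin{thm}\label{t2}
If moreover $k<n$, then
$$\liminf_{t\to1}\frac{d_{GH}\big((X,d_t),(Y,d_Y)\big)}{\sqrt{1-t}}\ge\frac16\sup_{y\in Y^\circ}\diam(X_y,\bo_y)>0.$$
\end{thm}

Without singular fibers the logarithms disappear.

\begin{cor}\label{c1}
If $S=\emptyset$, then $\omega(t)-f^*\omega_Y=O(1-t)$ in every $C^j(X,\omega_0)$, and the Gromov--Hausdorff distance in (iii) lies between two positive multiples of $\sqrt{1-t}$.
\end{cor}

A single nodal fiber makes an unbounded factor in (iii) necessary.

\begin{exmp}\label{ex}
Let $X$ be the blow-up of $\mathbb P^1\times\mathbb P^1$ at a point, $f:X\to\mathbb P^1$ a projection, and $\omega_0$ any K\"ahler metric in $2\pi c_1(X)+f^*[\chi]$. Near the node of the singular fiber, $f=x_1x_2$. By \eqref{semi} below, on the annulus $|y|<|x_1|<1$ in $X_y$ the metric $\bo_y$ is uniformly equivalent to $|\log|y||^{-1}|dx_1/x_1|^2$. This annulus separates $X_y$, so $\diam(X_y,\bo_y)\ge c|\log|y||^{1/2}$. By Theorem \ref{t2}, $d_{GH}/\sqrt{1-t}\to\infty$.
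\end{exmp}

\begin{rem}
For collapsing Calabi--Yau metrics, smooth convergence is due to Hein and Tosatti \cite{HT}, who note that their techniques also apply to the continuity method. Their proof uses an asymptotic expansion and iterated blow-ups, and gives no rate on the base. We use instead a short $L^2$ estimate. For Calabi--Yau metrics and for the continuity method at infinite time, the Gromov--Hausdorff limit was identified by Song, Tian and Zhang \cite{STZ} and Sz\'ekelyhidi \cite{Sz}; see also \cite{GSS2}. Our proof of (ii) separates points by holomorphic functions, as in \cite{DS,Sz}, but it needs neither tangent cones nor RCD spaces. For the K\"ahler--Ricci flow at a finite time, Jian and Song \cite{JS} proved Gromov--Hausdorff convergence to $Y$ and showed that all fibers have diameter $O(\sqrt{T-t})$. In Example \ref{ex}, Theorem \ref{t1}(i) shows that this uniform bound fails for the continuity method.
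\end{rem}

\begin{rem}
We do not determine the best power of the logarithm in (i) or (iii). Part (ii) shows that the singular fibers shrink to points, but we obtain no rate for their individual diameters.
\end{rem}

Section \ref{s2} constructs $\omega_Y$ and shows that the smooth fibers degenerate only logarithmically near $S$. Section \ref{s3} uses this to prove a rate of convergence for the potentials. Section \ref{s4} proves (i). Section \ref{s5} converts the rate for potentials into a rate for distances, and Section \ref{s6} identifies the limit space and completes the proofs.

\section{Construction of limiting metrics}\label{s2}

We put $p=n-k$ and usually omit $f^*$. The letters $C,c$ denote positive constants independent of $t$ and of the point considered. If $p=0$, the smooth fibers are points and the fiberwise statements are trivial.

\subsection{The limiting equation}
Fix a smooth volume form $\Omega$ with $\Ric(\Omega):=-\ddb\log\Omega=\omega_0-\chi$, and let $V=\int_{X_y}\omega_0^p$. On $Y^\circ$ write $f_*\Omega=V\nu$ and $\nu=G\chi^k$. Let $\mu_y$ be the probability measures on the fibers with $\Omega=\mu_y\otimes f_*\Omega$. As in \cite{ZZ}, Yau's theorem gives $\rho\in C^\infty(X^\circ)$ such that $\bo=\omega_0+\ddb\rho$ restricts to $\bo_y$ on each fiber. Then
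\begin{equation}\label{semi}
\bo_y^{\,p}=V\mu_y,\qquad\Omega=\bo^{\,p}\wedge\nu.
\end{equation}
We normalize $\rho$ by $\sum_{j=0}^p\int_{X_y}\rho\,\omega_0^j\wedge\bo^{\,p-j}=0$. Then $\rho$ has a zero on every fiber, and
\begin{equation}\label{deligne}
f_*\bo^{\,p+1}=f_*\omega_0^{p+1}\ge0.
\end{equation}

By the construction in \cite[Lemma 2.1]{DPa}, there is a smooth function $\ell_0\ge1$ on $Y^\circ$ with $\ddb\ell_0\le C\chi$ and, locally on $Y$, $\ell_0=-\log\sum|g_i|^2+O(1)$, where the $g_i$ generate the ideal of $S$. For small $\beta>0$ we have $e^{\beta\ell_0}\in L^1(\Omega)$. In a local embedding of $Y$, the $k\times k$ minors of $df$ have common zeros only over $S$. The \L ojasiewicz inequality therefore gives $c\le\Omega/(\omega_0^p\wedge\chi^k)\le e^{C\ell_0}$, and hence
\begin{equation}\label{loj}
c\le G\le e^{C\ell_0},\qquad\mu_y\le e^{C\ell_0}\omega_0^p.
\end{equation}
With the implicit function theorem it also shows that, near each of its points, $X_y$ is a graph of slope at most $1$ over a ball of radius $e^{-C\ell_0(y)}$. The fibers are connected and have fixed volume. Chaining the Euclidean Poincar\'e inequality along these graphs gives, for the metric $\omega_0|_{X_y}$,
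\begin{equation}\label{poin}
\int_{X_y}\Big|g-\fint_{X_y}g\Big|\le e^{C\ell_0(y)}\int_{X_y}|\nabla g|.
\end{equation}

For small $\eta>0$, \eqref{loj} gives $\int G^{1+\eta}\chi^k\le C\int e^{C\eta\ell_0}\Omega<\infty$. By \cite[Theorem 4.1]{EGZ}, applied on a resolution of $Y$, there is a unique bounded $\chi$-plurisubharmonic (psh) function $\psi$ with
\begin{equation}\label{limit}
\omega_Y^k=e^\psi\nu,\qquad\omega_Y:=\chi+\ddb\psi.
\end{equation}
Its smoothness on $Y^\circ$ will follow from Lemma \ref{C2}.

\subsection{Logarithmic estimates on the fibers}

\begin{lem}\label{skoda}
There is $\alpha\in(0,1)$ such that, for all $y\in Y^\circ$ and all smooth $\omega_0$-psh functions $w$ on $X_y$ with $\sup w=0$,
$$\int_{X_y}e^{-\alpha w}\mu_y\le e^{C\ell_0(y)},\qquad\int_{X_y}|w|\,\mu_y\le C\ell_0(y).$$
\end{lem}
\begin{proof}
The second inequality follows from the first by Jensen's inequality. By \eqref{fib}, $-K_X$ is $f$-ample. So, locally over $Y$, the fibers are subvarieties of $\mathbb P^N$ of a fixed degree $D$. On them $\omega_{FS}$ is uniformly equivalent to $\omega_0$, and differs from a multiple of $\omega_0$ by $\ddb$ of a uniformly bounded function. By \eqref{loj} and H\"older's inequality, it suffices to prove the first inequality for $\omega_{FS}$-psh functions and the measure $\mathsf m=\omega_{FS}^p|_{X_y}$.

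By Lelong's inequality, $X_y$ is covered by $Cr^{-2p}$ balls of radius $r$. A random linear subspace $\Lambda$ of codimension $p+1$ meets a ball of radius $2r$ with probability $O(r^{2p+2})$. Thus more than half of all $\Lambda$ stay at distance at least $c$ from $X_y$. Given a tangent $p$-plane of $\mathbb P^N$, for three quarters of all $\Lambda$ the projection from $\Lambda$ has Jacobian at least $c$ on this plane and on all nearby ones. By compactness of the space of tangent $p$-planes, we find a bounded number of projections $\pi_j:X_y\to\mathbb P^p$, with centers at distance at least $c$ from $X_y$, such that $\mathsf m$ is uniformly equivalent to $\sum_j\pi_j^*\omega_{FS}^p$.

Fix $\pi=\pi_j$. The function $w'=w+\log(|Z|^2/|\pi Z|^2)$ is $\pi^*\omega_{FS}$-psh and $w'-w$ is bounded. Let $w_1\ge\dots\ge w_D$ be its values on the fibers of $\pi$, counted with multiplicity. Each sum $w_1+\dots+w_i$ is continuous and $D\omega_{FS}$-psh on $\mathbb P^p$. By the uniform Skoda inequality on $\mathbb P^p$, there are numbers $a_i$, with $a_1=\sup w'$, such that $\int_{\mathbb P^p}e^{c|w_i-a_i|}\le C$. Collecting these numbers over all $j$, we obtain a set $\mathcal A\subset\mathbb R$ of bounded cardinality with $\max\mathcal A\ge-C$ and
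\begin{equation}\label{conc}
\mathsf m\{\dist(w,\mathcal A)\ge K\}\le Ce^{-cK}\quad(K>0),\qquad\mathsf m\{|w-a|\le C\}\ge c\quad(a\in\mathcal A).
\end{equation}

Suppose two consecutive elements of $\mathcal A$ differ by $2K+1$, with $K$ large. Let $[b,b+1]$ be the middle of this gap and $g=\min\{(w-b)_+,1\}$. Then
$$\int i\partial g\wedge\db g\wedge\omega_{FS}^{p-1}=-\int g\,\ddb w\wedge\omega_{FS}^{p-1}\le C.$$
The gradient of $g$ is supported in a set of measure $Ce^{-cK}$, so $\int|\nabla g|\le Ce^{-cK/2}$. On the other hand, $g=0$ and $g=1$ on sets of measure at least $c$. Now \eqref{poin} gives $K\le C\ell_0(y)$. Hence $\min\mathcal A\ge-C\ell_0(y)$, and the lemma follows from \eqref{conc}.
\end{proof}

Let $\Delta_y=\tr_{\bo_y}\ddb$ on $X_y$. The next diameter bound is the analogue of a result of Li and Tosatti \cite{LiT} for one-parameter Calabi--Yau degenerations.

\begin{lem}\label{green}
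We have $\diam(X_y,\bo_y)^2\le C\ell_0(y)$. If $\Delta_yw\le1$, then $w\ge\int w\,\mu_y-C\ell_0(y)$. Moreover $|\rho|\le C\ell_0$.
\end{lem}
\begin{proof}
Let $D$ be the diameter. Since $\Ric(\bo_y)>0$, balls of radius $D/4$ have $\mu_y$-measure at least $c$. Smoothing a distance function gives $g$ with $|\nabla g|\le2$, $|g|\le2D$, $\int g\,\mu_y=0$ and $\int g^2\mu_y\ge cD^2$. Solve $\omega_w^p=(1+g/4D)\,\bo_y^{\,p}$ for $\omega_w=\bo_y+\ddb w$, and put $P=\sum_{j=0}^{p-1}\bo_y^{\,j}\wedge\omega_w^{p-1-j}$. We may take $w$ to be the difference of two functions as in Lemma \ref{skoda}. So
$$\int i\partial w\wedge\db w\wedge P=\int w\,(\bo_y^{\,p}-\omega_w^p)\le C\ell_0(y),\qquad\int i\partial g\wedge\db g\wedge P\le C\int\bo_y\wedge P\le C.$$
By the Cauchy--Schwarz inequality, $cD\le\int g\,\ddb w\wedge P\le C\sqrt{\ell_0(y)}$.

When $\Ric\ge0$, the Green function relative to the normalized volume is at least $-CD^2$ \cite[Theorem 3.2]{BM}. This gives the second claim. Since $\Delta_y\rho\le p$, it follows that $\inf\rho\ge\int\rho\,\mu_y-C\ell_0$. Lemma \ref{skoda} gives $\sup\rho\le\int\rho\,\mu_y+C\ell_0$, and $\rho$ has a zero on $X_y$.
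\end{proof}

Let $\mathcal V=\ker df$ on $X^\circ$, and let $\mathcal H$ be its $\bo$-orthogonal complement. The restriction $\theta_H$ of a real $(1,1)$-form $\theta$ to $\mathcal H$ is regarded as a function on $X_y$ with values in the Hermitian forms on $T_yY$. Put
$$\Theta=\Ric(\nu)+\chi\quad\text{on }Y^\circ.$$
The following lemma rests on a formula of Schumacher \cite{Sc}. Green functions are used in the same way in \cite{BCS}.

\begin{lem}\label{pos}
We have $0\le\int_{X_y}(\omega_0)_H\,\mu_y\le\Theta$ and $\bo+C\ell_0\Theta\ge0$. If $w\in C^\infty(X^\circ)$ and $u(y)=\int_{X_y}w\,\mu_y$, then
\begin{equation}\label{avg}
\ddb u\ge\int_{X_y}(\ddb w)_H\,\mu_y-\Big(\sup_{X_y}w-u\Big)\Theta.
\end{equation}
\end{lem}
\begin{proof}
Let $\gamma=\bo_H$, and restrict to a curve in the base with coordinate $s$. Let $P$ be a local potential of $\bo$. Choose fiber coordinates that are normal at a given point and satisfy $P_{s\bar\beta}=0$ there. Differentiating $\gamma=P_{s\bar s}-P_{s\bar\beta}P^{\bar\beta\alpha}P_{\alpha\bar s}$ gives, at this point,
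$$\Delta_y\gamma=(\log\det P_{\alpha\bar\beta})_{s\bar s}-\sum|P_{s\bar\alpha\bar\beta}|^2.$$
By \eqref{semi}, $\ddb\log\det P_{\alpha\bar\beta}=\Theta-\omega_0$. Thus
$$\Delta_y\gamma=\Theta-q,\qquad q\ge(\omega_0)_H\ge0,\qquad\int q\,\mu_y=\Theta.$$
By \eqref{deligne}, $\int\gamma\,\mu_y\ge0$. Lemma \ref{green} then gives $\gamma\ge-C\ell_0\Theta$, which is the second claim. Finally, $\bo$ is closed, so
$$\ddb u=V^{-1}f_*(\ddb w\wedge\bo^{\,p})=\int\big((\ddb w)_H+\gamma\,\Delta_yw\big)\mu_y.$$
Since $\int\gamma\,\Delta_yw\,\mu_y=-\int(w-u)q\,\mu_y$, we obtain \eqref{avg}.
\end{proof}

Locally $\chi$ is the restriction of a smooth ambient K\"ahler metric, so $\Ric(\chi)\le C\chi$ on $Y^\circ$ by the Gauss equation. For a large constant $C_1$, the function $\ell=C_1\ell_0+\log G$ therefore satisfies
\begin{equation}\label{ell}
\ell_0\le\ell\le C\ell_0,\qquad\ddb\ell+\Theta\le C\chi.
\end{equation}
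We use $\ell$ from now on, and fix $\beta>0$ with $e^{2\beta\ell}\in L^1(\Omega)$.

\section{Estimates and convergence of potentials}\label{s3}

It is convenient to reparametrize \eqref{lt}. Put
$$\e=\frac{1-t}t,\qquad L=\log\frac1\e,\qquad\omega=\omega_\e=\frac{\omega(t)}t.$$
We always take $\e$ small. Then
\begin{equation}\label{ric}
\Ric(\omega)=(1+\e)\omega_0-\omega,
\end{equation}
and there is a smooth function $\vp=\vp_\e$ with
\begin{equation}\label{ma}
\omega=\chi+\e\omega_0+\ddb\vp,\qquad\omega^n=\tbinom nk\e^pe^\vp\Omega.
\end{equation}
We write $d_\e$ and $B(x,r)$ for the distance and the balls of $\omega_\e$. We also put $dv=\omega^n/\int_X\omega^n$ and $\Delta_\omega=\tr_\omega\ddb$.

We shall use the estimate of \cite{DP,EGZ08}: if $(\chi+\e\omega_0+\ddb w)^n=\e^pF\,\Omega$ with $F$ bounded in $L^2(\Omega)$, then the oscillation of $w$ is bounded independently of $\e$. The next lemma is known \cite{ZZ,FGS}.

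\begin{lem}\label{basic}
We have $|\vp|\le C$, $\tr_\omega\chi\le C$ and $\diam(X,\omega)\le C$.
\end{lem}
\begin{proof}
The maximum principle gives $\sup\vp\le C$, and integrating \eqref{ma} gives $\sup\vp\ge-C$. The estimate just quoted then bounds $\vp$. The Schwarz lemma \cite{Y78} and \eqref{ric} give $\Delta_\omega(\log\tr_\omega\chi-K\vp)\ge\tr_\omega\chi-C$ for large $K$, so $\tr_\omega\chi\le C$. The classes $[\omega]$ are bounded and $dv$ is uniformly equivalent to $\Omega$. Hence the diameter is bounded by \cite[Theorem 1.1]{GPSS}.
\end{proof}

Since $\Ric(\omega)\ge-\omega$, the following standard facts hold uniformly for $r\le1$ (see \cite{SC,CC}).
\begin{itemize}
\item[(a)] The measure $v$ is doubling, and $v(B(x,r))\ge cr^{2n}$.
\item[(b)] The Poincar\'e inequality holds on $B(x,r)$ with constant $Cr$.
\item[(c)] If $F\ge0$ and $\Delta_\omega F\ge-Cr^{-2}F$ on $B(x,r)$, then $F(x)\le C\fint_{B(x,r)}F\,dv$.
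\item[(d)] There is a cutoff function $\zeta$, equal to $1$ on $B(x,r)$ and supported in $B(x,2r)$, with $|\Delta_\omega\zeta|\le Cr^{-2}$.
\end{itemize}

Our barriers will be subsolutions only outside a small set, so we need the following comparison principle. Let $(M,\vartheta,\mathsf m,\phi)$ be either $(X,\chi+\e\omega_0,\binom nk\e^p\Omega,\vp)$ or $(Y,\chi,\nu,\psi)$. Write $MA(\Phi)=(\vartheta+\ddb\Phi)^{\dim M}$, so that $MA(\phi)=e^\phi\mathsf m$. Put $A=4(n+1)/\beta$.

\begin{lem}\label{comp}
Let $\Phi$ be $\vartheta$-psh with $|\Phi|\le C$, and suppose $MA(\Phi)\ge e^{\Phi-\delta}\mathsf m$ on $\{\ell<AL/4\}$ for some $\delta\ge0$. Then $\Phi\le\phi+\delta+C'\e$.
\end{lem}
\begin{proof}
Solve $MA(w)=ae^{\beta\ell}\mathsf m$, where $a\ge c$ is the normalizing constant. We may assume $|w|\le C$. On $X$ this is the estimate quoted above. On $Y$ it follows from \cite{EGZ}, because $e^{\beta\ell}G\in L^{1+\eta}(\chi^k)$ for small $\eta$ by \eqref{loj}. For $\Phi'=(1-\e)\Phi+\e w$ we have
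$$MA(\Phi')\ge(1-\e)^nMA(\Phi)+\e^nMA(w).$$
On $\{\ell\ge AL/4\}$ the last term is at least $c\e^{-1}\mathsf m$. Hence $MA(\Phi')\ge e^{\Phi'-\delta-C\e}\mathsf m$ everywhere. The comparison principle for bounded quasi-psh functions gives $\Phi'-\delta-C\e\le\phi$.
\end{proof}

Let $u(y)=\int_{X_y}\vp\,\mu_y$ and $\theta=\int_{X_y}\omega_H\,\mu_y$.

\begin{lem}\label{sub}
On $Y^\circ$ we have $\chi+\ddb u+C\e\ell\,\Theta\ge\theta>0$ and $\theta^k\ge e^u\nu$. There is also a smooth function $\tilde u$ on $Y^\circ$ with
$$(1+C\e)\chi+\ddb\tilde u\ge0,\qquad\sup_{X_y}\vp-C\e\ell\le\tilde u\le u+C\e.$$
\end{lem}
\begin{proof}
The function $\vp/\e$ is $\omega_0$-psh on the fibers, so $\sup_{X_y}\vp-u\le C\e\ell$ by Lemma \ref{skoda}. The first inequality now follows from Lemma \ref{pos}. The determinant of a positive Hermitian matrix is at most the product of the determinants of its diagonal blocks. So \eqref{ma} and \eqref{semi} give
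$$\frac{\omega_H^k}\nu\cdot\frac{(\omega|_{X_y})^p}{\e^p\,\bo_y^{\,p}}\ge e^\vp.$$
The second factor has $\mu_y$-average $1$. Take logarithms and integrate against $\mu_y$. Concavity of $\log\det$ and of $\log$ gives $\log(\theta^k/\nu)\ge u$.

Put $m=\alpha/\e$ and $\tilde u=-m^{-1}\log\big(G\int_{X_y}e^{-m\vp}\mu_y\big)$. The two bounds for $\tilde u$ follow from Lemma \ref{skoda}, Jensen's inequality and \eqref{loj}. Next,
$$\Ric(e^{-m\vp}\Omega)+(m+1)\chi=m\omega+(1-m\e)\omega_0>0.$$
Berndtsson's theorem \cite[Theorem 1.2]{Be} says that, for a proper K\"ahler submersion and a semipositive line bundle $F$, the $L^2$ metric on $f_*(K_{X/Y}+F)$ is semipositive. Taking $F=-K_X$, locally over $Y^\circ$, we get $\Ric(e^{-m\tilde u}\chi^k)+(m+1)\chi\ge0$. Since $\Ric(\chi)\le C\chi$, the lemma is proved.
\end{proof}

\begin{thm}\label{pot}
On $X^\circ$ we have
$$-C\e L^2\le\vp_\e-\psi\le C\e(L^2+\ell).$$
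In particular $\omega_\e\to f^*\omega_Y$ as currents on $X$.
\end{thm}
\begin{proof}
Let $K$ be a large constant and $\kappa=C_2K\e L$, where $C_2$ is the constant in \eqref{ell}.

\emph{Lower bound.} Put
$$\Phi_1=(1-\kappa)\psi+\e\rho-K\e L\ell,\qquad\Phi_2=(1-\kappa)\psi-\tfrac12KA\e L^2.$$
By \eqref{ell},
$$\chi+\e\omega_0+\ddb\Phi_1\ge(1-\kappa)\omega_Y+\e(\bo+KL\Theta).$$
On $\{\ell<AL\}$ the form $\bo+KL\Theta$ is semipositive by Lemma \ref{pos}, and $|\rho|\le CL$. On this set, therefore,
$$MA(\Phi_1)\ge(1-\kappa)^k\tbinom nk\e^pe^\psi\Omega\ge e^{\Phi_1-C\e L}\tbinom nk\e^p\Omega.$$
Also $\Phi_1-\Phi_2=O(\e L)-K\e L(\ell-AL/2)$ there. This is positive where $\ell\le AL/4$ and negative where $\ell\ge3AL/4$. So the function $\Phi$ equal to $\max\{\Phi_1,\Phi_2\}$ on $\{\ell<AL\}$, and to $\Phi_2$ elsewhere, satisfies the hypotheses of Lemma \ref{comp}. Hence $\Phi_2\le\Phi\le\vp+C\e L$.

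\emph{Upper bound.} Put
$$U_1=u-K\e L\ell,\qquad U_2=\max\{\tilde u-\tfrac12KA\e L^2,\,-C_3\},$$
where the constant $C_3$ exceeds $\sup|\vp|+1$. By Lemma \ref{sub} and \eqref{ell}, $(1+\kappa)\chi+\ddb U_1\ge\theta$ on $\{\ell<AL\}$, and $U_2$ is bounded and $(1+\kappa)\chi$-psh on $Y^\circ$. On $\{\ell<AL\}$ we again have $U_1-U_2=O(\e L)-K\e L(\ell-AL/2)$. Glue as before to obtain a function $U$. Then $U/(1+\kappa)$ extends to a bounded $\chi$-psh function on $Y$. Since $\theta^k\ge e^u\nu$, it satisfies the hypotheses of Lemma \ref{comp} with $\delta=C\e L$. Hence $\tilde u\le\psi+C\e L^2$, and we conclude by $\sup_{X_y}\vp\le\tilde u+C\e\ell$.
\end{proof}

\section{Smooth convergence away from singular fibers}\label{s4}

In this section we work over a coordinate ball $B\subset\subset Y^\circ$, which we shrink when necessary. Constants may depend on $B$. The first two lemmas follow the strategy of \cite{To,TWY,ZZ}. We use the following theorem of Wang \cite{W}: a psh function $w$ with bounded Laplacian, such that $\det w_{i\bar j}$ is positive and H\"older continuous, satisfies an interior $C^{2,\alpha}$ estimate.

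\begin{lem}\label{C2}
Over $B$ we have $c(\chi+\e\omega_0)\le\omega\le C(\chi+\e\omega_0)$. The current $\omega_Y$ is a smooth K\"ahler metric on $Y^\circ$.
\end{lem}
\begin{proof}
Since $\omega^p\wedge\chi^k\le C(\tr_\omega\chi)^k\omega^n$, we have $(\omega|_{X_y})^p\le C\e^p\omega_0^p$. Yau's $L^\infty$ estimate on the fibers gives $|\vp-u|\le C\e$. Lemma \ref{sub} gives $\Delta_\omega(\vp-u)\le C-\e\tr_\omega\omega_0$, and the Schwarz lemma gives $\Delta_\omega\log\tr_\omega\omega_0\ge-C-C\tr_\omega\omega_0$. For a cutoff function $\zeta$ on $B$ and large $K$, it follows that
$$\Delta_\omega\Big(\log(\e\zeta^2\tr_\omega\omega_0)-K\frac{\vp-u}\e\Big)\ge\tr_\omega\omega_0-\frac C\e-\frac C{\zeta^2}.$$
The maximum principle gives $\e\zeta^2\tr_\omega\omega_0\le C$. Together with Lemma \ref{basic} this is the lower bound, and the upper bound follows from \eqref{ma}. Letting $\e\to0$ gives $c\chi\le\omega_Y\le C\chi$ on $B$. Now \eqref{limit}, \cite{W} and the Schauder estimates show that $\psi$ is smooth.
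\end{proof}

Put
$$\hat\omega=\omega_Y+\e\bo,\qquad h=\vp-\psi-\e\rho,\qquad\eta=\omega-\hat\omega=\ddb h.$$
For small $\e$ the form $\hat\omega$ is K\"ahler over $B$ and uniformly equivalent to $\omega$. By Theorem \ref{pot}, $|h|\le C\e L^2$, and $\omega^n/\hat\omega^n\to1$ uniformly.

\begin{lem}\label{C0}
$|\eta|_{\hat\omega}\to0$ uniformly over $B$.
\end{lem}
\begin{proof}
For a cutoff function $\zeta$ on the base, $\int\zeta(\tr_\omega\hat\omega-n)\,dv=-\int h\,\Delta_\omega\zeta\,dv\to0$. The eigenvalues $\lambda_i$ of $\hat\omega$ relative to $\omega$ have product tending to $1$. So $\sum(\lambda_i-1-\log\lambda_i)\to0$ in $L^1$, and hence $\tr_\omega\omega_Y\to k$ in $L^1$. The Schwarz lemma gives $\Delta_\omega\tr_\omega\omega_Y\ge-C$. Applying (a) and (c) to $(\tr_\omega\omega_Y-k)_++r^2$, with $r$ arbitrarily small, we obtain
\begin{equation}\label{trace}
\tr_\omega\omega_Y\le k+o(1)\quad\text{uniformly}.
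\end{equation}

Suppose that $|\eta|_{\hat\omega}(x_j)\ge c$ along a sequence $\e_j\to0$, with $x_j\to x\in X_y$. Trivialize $f$ smoothly near $X_y$, pull back by $(z,w)\mapsto(f(x_j)+\sqrt{\e_j}z,w)$, and divide the metrics by $\e_j$. The complex structures converge smoothly to the product structure on $\mathbb C^k\times X_y$, and $\hat\omega$ converges smoothly to $\omega_e+\bo_y$ with $\omega_e$ flat. By Lemma \ref{C2}, the function $\vp-\psi$ has bounded gradient for $\omega_0$, hence for the rescaled metrics. So \cite{W} applies to \eqref{ma}, and a subsequence of the rescaled $\omega$ converges in $C^0_{loc}$ to a smooth K\"ahler metric $\omega'$. It satisfies $\omega'^n=(\omega_e+\bo_y)^n$ and, by \eqref{trace}, $\tr_{\omega'}\omega_e\le k$. Its restriction to each fiber is cohomologous to $\bo_y$.

The $k$ nonzero eigenvalues of $\omega_e$ relative to $\omega'$ have sum at most $k$. Their product equals $(\omega'|_{\rm fiber})^p/\bo_y^{\,p}$, which has average $1$ on each fiber. By the arithmetic-geometric mean inequality they all equal $1$. Calabi's uniqueness theorem then gives $\omega'|_{\rm fiber}=\bo_y$. The mixed part of $\omega'$ is the real part of $\sum dz^a\wedge\alpha_a$, where the $\alpha_a$ are fiberwise $(0,1)$-forms. As $d\omega'=0$ and $\omega'|_{\rm fiber}$ is independent of $z$, each $\alpha_a$ is $d$-closed on the fibers. It therefore vanishes, because $X_y$ is Fano. Thus $\omega'=\omega_e+\bo_y$, a contradiction.
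\end{proof}

For higher derivatives we rescale the components of tensors but keep the coordinates fixed. Let $\Pi$ be the projection onto $\mathcal V$ along $\mathcal H$, and let $R=1+(\e^{-1/2}-1)\Pi$. For a $2$-form $\Xi$ put $\Xi^\sharp=\Xi(R\,\cdot,R\,\cdot)$. Then
$$\hat\omega^\sharp=\omega_*+\e\gamma,\qquad\omega_*:=\omega_Y+\bo(\Pi\,\cdot,\Pi\,\cdot),$$
where $\gamma=\bo_H$ is extended by zero on $\mathcal V$. The Hermitian metric $\omega_*$ is independent of $\e$, and $|\Xi|_{\hat\omega}$ is uniformly equivalent to $|\Xi^\sharp|_{\omega_*}$. Let $E=\eta^\sharp$.

\begin{thm}\label{smooth}
For every $j$ we have $\|E\|_{C^j(\omega_*)}\le C_j\e L^2$ over compact subsets of $Y^\circ$.
\end{thm}
\begin{proof}
Let $\nabla$ be the Chern connection of $\omega_*$, and put $|E|_m=\sum_{i\le m}|\nabla^iE|$. Take concentric balls $B_r\subset B$, $r\le2$. Write $\|\cdot\|_{m,r}$ for the $W^{m,2}$ norm on $f^{-1}(B_r)$ defined by $\omega_*$, and put $\|\cdot\|_{-1,r}=0$.

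\emph{Step 1.} We claim that for $1\le r<s\le2$ and $m\ge0$,
\begin{equation}\label{lin}
\|E\|_{m,r}\le C\|\tr_{\omega_*}E\|_{m,s}+C\e\|E\|_{m,s}+\frac C{(s-r)^2}\big(\|E\|_{m-1,s}+\|h\|_{0,s}\big).
\end{equation}
Fix finitely many real vector fields that span $TX$ over $\overline B_2$, each vertical or a lift of a coordinate field. The flow of such a field $W$ preserves $\mathcal V$, so $\mathcal L_W\Pi$ takes values in $\mathcal V$. Hence
$$R^{-1}\mathcal L_WR=(1-\e^{1/2})\,\mathcal L_W\Pi,$$
which is bounded in every $C^j$ uniformly in $\e$. It follows that $(\mathcal L_W\Xi)^\sharp$ equals $\nabla_W\Xi^\sharp$ plus a zeroth order term in $\Xi^\sharp$ with uniformly smooth coefficients.

Let $m\ge1$ and $\Xi=\mathcal L_{W_1}\cdots\mathcal L_{W_m}\eta$. Then $\Xi^\sharp=\nabla_{W_1}\cdots\nabla_{W_m}E+O(|E|_{m-1})$. Since $R$ commutes with $J$, the form $E$ has type $(1,1)$. Therefore
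$$|\Xi^{2,0}|_{\hat\omega}\le C|E|_{m-1},\qquad|\tr_{\hat\omega}\Xi|\le C|\tr_{\omega_*}E|_m+C\e|E|_m+C|E|_{m-1}.$$
Since $\eta$ is closed, $\Xi=d\sigma$ with $\sigma=\iota_{W_1}\mathcal L_{W_2}\cdots\mathcal L_{W_m}\eta$. Here $|\sigma|_{\hat\omega}\le C|E|_{m-1}$, because $|W_1|_{\hat\omega}\le C$. The pointwise Hodge--Riemann relations give
$$|\Xi|^2_{\hat\omega}\,\hat\omega^n\le-C_n\,\Xi\wedge\Xi\wedge\hat\omega^{n-2}+C\big(|\tr_{\hat\omega}\Xi|^2+|\Xi^{2,0}|_{\hat\omega}^2\big)\hat\omega^n$$
for a dimensional constant $C_n>0$. Let $\zeta$ be a cutoff function on the base between $B_r$ and $B_s$, so that $|d\zeta|_{\hat\omega}\le C/(s-r)$. The fibers are compact and $\hat\omega$ is closed. Stokes' theorem gives
$$\int\zeta^2\,\Xi\wedge\Xi\wedge\hat\omega^{n-2}=-2\int\zeta\,d\zeta\wedge\sigma\wedge\Xi\wedge\hat\omega^{n-2}.$$
By the Cauchy--Schwarz inequality,
\begin{equation}\label{hr}
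\int\zeta^2|\Xi|^2_{\hat\omega}\,\hat\omega^n\le C\int\Big(\zeta^2|\tr_{\hat\omega}\Xi|^2+\zeta^2|\Xi^{2,0}|^2_{\hat\omega}+|d\zeta|^2_{\hat\omega}|\sigma|^2_{\hat\omega}\Big)\hat\omega^n.
\end{equation}
Divide by $\e^p$ and sum over the $m$-tuples of vector fields. This proves \eqref{lin} for $m\ge1$. For $m=0$, use \eqref{hr} with $\Xi=\eta$, $\sigma=\frac i2(\db-\partial)h$ and $\zeta=\zeta_1^2$, together with
$$\int\zeta_1^2|dh|^2_{\hat\omega}\,\hat\omega^n\le C\int\big(\zeta_1^2|h|\,|\tr_{\hat\omega}\eta|+h^2|d\zeta_1|^2_{\hat\omega}\big)\hat\omega^n.$$

\emph{Step 2.} We have $\omega_*^n=\binom nke^\psi\Omega$ and $(\omega^\sharp)^n=\e^{-p}\omega^n$. So \eqref{ma} becomes
$$\tr_{\omega_*}E=h+\e(\rho-\tr_{\omega_*}\gamma)+Q(E+\e\gamma),\qquad Q(N)=\tr_{\omega_*}N-\log\frac{(\omega_*+N)^n}{\omega_*^n}.$$
The function $Q$ is independent of $\e$ and vanishes to second order at $N=0$. The Gagliardo--Nirenberg inequalities give the Moser estimate $\|Q(N)\|_{m,s}\le C_m\|N\|_{L^\infty}\|N\|_{m,s}$ when $\|N\|_{L^\infty}$ is small. By Lemma \ref{C0}, $\|E\|_{L^\infty}\to0$.

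We now argue by induction on $m$, shrinking the ball at each step. Suppose $\|E\|_{m-1,2}\le C\e L^2$. The endomorphism $R^{-1}$ is uniformly smooth, so $\ddb h$ satisfies the same bound. Interior elliptic estimates for $\omega_0$ give $\|h\|_{m,3/2}\le C\e L^2$. For $\e$ small, depending on $m$, \eqref{lin} becomes
$$\|E\|_{m,r}\le\tfrac18\|E\|_{m,s}+C(s-r)^{-2}\e L^2,\qquad1\le r<s\le3/2.$$
Iterate along $r_i=3/2-2^{-i-1}$, noting that $\|E\|_{m,3/2}$ is finite for each $\e$. This gives $\|E\|_{m,1}\le C\e L^2$. The Sobolev embedding theorem finishes the proof.
\end{proof}

\section{The rate of Gromov--Hausdorff convergence}\label{s5}

In this section $\Delta=2\Delta_\omega$ is the Riemannian Laplacian and all integrals are against $dv$. For a real $(1,1)$-form $\theta$ we write $\theta(\xi)=\theta(\xi,J\xi)$, so that $\omega(\xi)=|\xi|^2$. Put
$$\tau=\sqrt\e\,L.$$
By Theorem \ref{pot}, the potentials of $\omega_\e$, $\omega_{2\e}$ and $\omega_Y$ differ by about $\tau^2$. We show that their distances differ by at most about $\tau$. For other comparisons between potentials and distances see \cite{Li,GSS1}. To get the square root we average over an entropic interpolation, whose basic identities can be found in \cite{Le,GT}.

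Let $\mathcal G_\e$ be the set of $x\in X^\circ$ such that $\fint_{B(x,r)}\tr_\omega(\omega_{2\e}+\omega_Y)\le\e^{-n-1}$ for all $r>0$. The integral of this trace over $X$ is cohomological and bounded. The maximal inequality therefore gives
\begin{equation}\label{good}
\Omega(X\setminus\mathcal G_\e)\le C\e^{n+1}.
\end{equation}

\begin{prop}\label{dist}
Let $\omega'$ be $\omega_{2\e}$ or $f^*\omega_Y$. Let $F$ be a bounded locally Lipschitz function on $X^\circ$ such that, almost everywhere, $dF(\xi)^2\le\omega'(\xi)$ for all $\xi$. Then
$$F(x_1)-F(x_0)\le d_\e(x_0,x_1)+C\tau L\qquad\text{for all }x_0,x_1\in\mathcal G_\e.$$
\end{prop}
\begin{proof}
Let $\vp'$ be $\vp_{2\e}$ or $\psi$, accordingly. We have $|\nabla F|^2\le\tr_\omega\omega'\in L^1$. Since $f^{-1}(S)$ has zero capacity, $F\in W^{1,2}(X)$.

\emph{Step 1: averages over balls.} Let $\e^{n+1}\le r\le4\tau$. By Jensen's inequality and (a), $\fint_{B(x,2r)}\ell\le CL$. By Theorem \ref{pot}, the averages of $|\vp-\psi|$ and $|\vp'-\psi|$ over $B(x,2r)$ are then at most $C\tau^2$. Since $\omega_Y\ge0$, we have the inequality of currents
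$$\omega'+\e\omega_0\le3\omega+\ddb(\vp'+2\psi-3\vp).$$
Testing its trace against the cutoff function in (d) gives
\begin{equation}\label{ball}
\fint_{B(x,r)}\tr_\omega(\omega'+\e\omega_0)\le C\tau^2/r^2.
\end{equation}
Put $\tilde F(x)=\fint_{B(x,\tau)}F$. By \eqref{ball} and (b), for all $x,x'\in X$,
\begin{equation}\label{coarse}
\fint_{B(x,\tau)}|F-\tilde F|\le C\tau,\qquad|\tilde F(x)-\tilde F(x')|\le C_0\big(d_\e(x,x')+\tau\big).
\end{equation}
For $x\in\mathcal G_\e$, apply (b) at the radii $2^{-j}\tau$. There are $O(L)$ radii larger than $\e^{n+1}$, and each contributes $C\tau$ by \eqref{ball}. The others contribute $C\e^{(n+1)/2}$ in total. So $|F(x)-\tilde F(x)|\le C\tau L$, and it suffices to prove the proposition for $\tilde F$.

\emph{Step 2: truncation of the potential.} Choose $A'$ such that $Z=\{\ell>A'L\}\cup f^{-1}(S)$ satisfies $v(Z)\le\tau^{2n+2}$. Let $g$ be a regularized maximum, with parameter $\tau^2$, of
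$$(1-C_2K\e)\vp'-K\e\ell-\vp\qquad\text{and}\qquad-K'\tau^2.$$
Choose $K$ and then $K'$ large. By Theorem \ref{pot}, $|g|\le C\tau^2$. Moreover $g$ equals the first function outside $Z$, and the second near $f^{-1}(S)$. So $g$ is smooth on $X$, and by \eqref{ell}
\begin{equation}\label{om2}
\omega'':=\omega+\e\omega_0+\ddb g\ge0\ \text{ on }X,\qquad\omega''\ge(1-C\e)\omega'\ \text{ on }X\setminus Z.
\end{equation}
The function $g_1=g+C\tau^2$ lies in $[0,2C\tau^2]$ and satisfies $\Delta g_1^2\ge2|\nabla g|^2-C\tau^2(1+\e\tr_\omega\omega_0)$. Testing against a cutoff function and using \eqref{ball}, we obtain
\begin{equation}\label{gradg}
\fint_{B(x,\tau)}|\nabla g|^2\le C\tau^2.
\end{equation}

\emph{Step 3: the interpolation.} Put $r_i=d_\e(x_i,\cdot)$ and $D=d_\e(x_0,x_1)+3\tau$. For $s\in[0,D]$ solve
\begin{align*}
\partial_sa&=\tau\Delta a-\tfrac12|\nabla a|^2,&a|_{s=0}&=C_0r_0,\\
-\partial_sb&=\tau\Delta b-\tfrac12|\nabla b|^2,&b|_{s=D}&=C_0r_1.
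\end{align*}
Thus $e^{-a/2\tau}$ and $e^{-b/2\tau}$ solve the forward and backward heat equations with diffusion coefficient $\tau$. Write $\Gamma_2(a)=|\nabla^2a|^2+\Ric(\nabla a,\nabla a)$. The Bochner formula gives
\begin{equation}\label{boch}
(\partial_s-\tau\Delta+\nabla a\cdot\nabla)\tfrac12|\nabla a|^2=-\tau\Gamma_2(a),
\end{equation}
and similarly for $b$. By the maximum principle $|\nabla a|+|\nabla b|\le C$. Laplacian comparison gives $\Delta r_0^2\le C$ weakly, so
$$\frac{r_0^2}{2(s+\tau)}+C\tau\log\Big(1+\frac s\tau\Big)+\frac{C_0^2\tau}2$$
is a supersolution that dominates $a$ at $s=0$. Hence $a(x_1,D)\le D/2+C\tau L$.

The integral $I=\int e^{-(a+b)/2\tau}$ is independent of $s$. Evaluating it at $s=D$, on the ball $B(x_1,\tau)$, gives $-2\tau\log I\le D/2+C\tau L$. The probability densities $\varrho_s=I^{-1}e^{-(a+b)/2\tau}$ satisfy
\begin{equation}\label{cont}
\partial_s\varrho=-\dv(\varrho\,\xi)=-\tau\Delta\varrho-\dv(\varrho\nabla a),\qquad\xi:=\tfrac12\nabla(a-b).
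\end{equation}
Since $|\nabla\log\varrho|\le C/\tau$, the doubling property gives
\begin{equation}\label{rhoavg}
\varrho\le C\tau^{-2n},\qquad\int\Phi\varrho\le C\sup_x\fint_{B(x,\tau)}\Phi\quad\text{for }\Phi\ge0.
\end{equation}
In particular the entropy $\mathcal E(s)=\int\varrho\log\varrho$ lies in $[0,CL]$.

By \eqref{cont}, $\frac d{ds}\int a\varrho=\frac12\int|\nabla a|^2\varrho$, and symmetrically $\frac d{ds}\int b\varrho=-\frac12\int|\nabla b|^2\varrho$. Also
\begin{equation}\label{ent}
\int(a+b)\varrho=-2\tau\mathcal E-2\tau\log I\le\frac D2+C\tau L.
\end{equation}
Average \eqref{ent} at $s=0$ and $s=D$, and use $|\xi|^2\le\frac12(|\nabla a|^2+|\nabla b|^2)$. This gives
\begin{equation}\label{action}
C_0\int(r_0\varrho_0+r_1\varrho_D)+\frac12\int_0^D\!\!\int|\xi|^2\varrho\le\frac D2+C\tau L.
\end{equation}
Differentiating the identity in \eqref{ent} twice and using \eqref{boch} gives $\mathcal E''=\frac12\int(\Gamma_2(a)+\Gamma_2(b))\varrho$. By \eqref{ric},
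$$H(s)^2:=\int\big(|\nabla^2a|^2+|\nabla^2b|^2+\omega_0(\nabla a)+\omega_0(\nabla b)\big)\varrho\le2\mathcal E''+C.$$
Multiply by $s(D-s)/D$ and integrate by parts. We obtain $\int_0^DD^{-1}s(D-s)H^2\,ds\le CL$. With the Cauchy--Schwarz inequality,
\begin{equation}\label{H}
\int_\tau^{D-\tau}H^2\,ds\le CL/\tau,\qquad\int_\tau^{D-\tau}H\,ds\le CL.
\end{equation}

\emph{Step 4: the action for $\omega''$.} We have $\ddb g(\xi)=\frac12\big(\nabla^2g(\xi,\xi)+\nabla^2g(J\xi,J\xi)\big)$. For $W=\xi$ or $W=J\xi$, two integrations by parts give
$$\int\nabla^2g(W,W)\varrho=-\int\langle\nabla g,\nabla_WW+(\dv W)W\rangle\varrho+\int g\,\dv\big(\langle\nabla\varrho,W\rangle W\big).$$
The first term on the right is at most $C\tau H$, by \eqref{gradg} and \eqref{rhoavg}. The second is at most $C\tau^2\int(|\nabla^2\varrho|+|\nabla\varrho||\nabla W|)$. Now $\int|\nabla\log\varrho|^2\varrho=-\int(\Delta\log\varrho)\varrho\le CH/\tau$, so this term is also at most $C\tau H$. Moreover $\e\int\omega_0(\xi)\varrho\le\e H^2$. Since $\e L\le\tau^2$, \eqref{H} yields
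\begin{equation}\label{action2}
\int_\tau^{D-\tau}\!\!\int\omega''(\xi)\varrho\le\int_0^D\!\!\int|\xi|^2\varrho+C\tau L.
\end{equation}

\emph{Step 5: conclusion.} By \eqref{cont}, $\frac d{ds}\int F\varrho=\int dF(\xi)\varrho$. By \eqref{ball} and \eqref{rhoavg}, $\int(\tr_\omega\omega')\varrho\le C$. So this derivative is bounded, and the part of the integral over $Z$ is at most $C(\int_Z\varrho)^{1/2}\le C\tau$. Outside $Z$, \eqref{om2} gives $dF(\xi)\le\frac12+\frac12\omega''(\xi)+C\e\,\omega'(\xi)$. Using \eqref{action2} and then \eqref{action}, we find
$$\int F\varrho_D-\int F\varrho_0\le D-C_0\int(r_0\varrho_0+r_1\varrho_D)+C\tau L.$$
By \eqref{coarse} and \eqref{rhoavg}, $\tilde F(x_1)-\tilde F(x_0)$ exceeds the left side by at most $C_0\int(r_0\varrho_0+r_1\varrho_D)+C\tau$. Hence $\tilde F(x_1)-\tilde F(x_0)\le D+C\tau L$, and the proposition is proved.
\end{proof}

Let $(\hat Y,d_Y)$ be the metric completion of $(Y^\circ,\omega_Y)$, and put $\mathcal G^*_\e=\bigcap_{j\ge0}\mathcal G_{2^{-j}\e}$.

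\begin{thm}\label{gh}
The set $\mathcal G_\e^*$ is $\sqrt\e$-dense in $(X,d_\e)$, its image under $f$ is $2\sqrt\e$-dense in $\hat Y$, and
$$|d_\e(x,x')-d_Y(f(x),f(x'))|\le C\sqrt\e\,L^2\qquad\text{for }x,x'\in\mathcal G^*_\e.$$
Consequently $\hat Y$ is compact, $d_{GH}((X,d_\e),\hat Y)\le C\sqrt\e\,L^2$, and $d_\e\to f^*d_Y$ pointwise on $X^\circ\times X^\circ$.
\end{thm}
\begin{proof}
Apply Proposition \ref{dist} to a truncation of $d_Y(f(x),f(\cdot))$. This gives $d_Y(f(x),f(x'))\le d_\e(x,x')+C\sqrt\e L^2$. Next apply it, with parameter $\e_{j+1}=2^{-j-1}\e$, to $d_{\e_j}(x,\cdot)$. This gives
$$d_{\e_j}(x,x')\le d_{\e_{j+1}}(x,x')+C2^{-j/2}\sqrt\e\,(L+j)^2.$$
Every path in $Y^\circ$ from $f(x)$ to $f(x')$ lifts to a path in $X^\circ$ from $x$ to $x'$. So Theorem \ref{smooth} gives $\limsup_jd_{\e_j}(x,x')\le d_Y(f(x),f(x'))$. Summing over $j$ proves the displayed estimate.

By \eqref{good}, $\Omega(X\setminus\mathcal G_\e^*)\le C\e^{n+1}$. By (a), $\mathcal G_\e^*$ meets every ball of radius $\sqrt\e$ for each of the distances $d_{\e_j}$, $j\ge0$. Given $x\in X^\circ$, choose $x_j\in\mathcal G^*_{\e_j}$ and $x_j'\in\mathcal G_\e^*$ with $d_{\e_j}(x,x_j)\le\sqrt{\e_j}$ and $d_{\e_j}(x,x_j')\le\sqrt\e$. Then $f(x_j)\to f(x)$, because $\omega_{\e_j}\ge c\chi$. The displayed estimate at $\e_j$ gives $d_Y(f(x_j),f(x'_j))\le\sqrt\e+o(1)$. This proves the density of $f(\mathcal G^*_\e)$. The last assertions follow, again using $\omega_\e\ge c\chi$.
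\end{proof}

\section{Identification of the limit space}\label{s6}

Since $\omega_Y\ge c\chi$, the identity of $Y^\circ$ extends to a continuous surjection $\hat Y\to Y$. We show that it is injective.

Fix $y_0\in Y$ and a local embedding $z$ of $Y$ centered at $y_0$. Let $M=\{|z\circ f|<r_0\}$, where $r_0$ is small and generic. Then $M$ is a pseudoconvex domain in $X$ with smooth boundary. Write $\chi=\ddb\phi_\chi$ near $f(\overline M)$, and put
$$\phi=\psi+\phi_\chi,\qquad\phi_\e=\vp_\e+\phi_\chi,$$
normalized by $\phi(y_0)=0$. The functions $\phi_\e$ are uniformly bounded and converge to $\phi$ on $M\cap X^\circ$. Holomorphic functions on $M$ are constant on the fibers, so we regard them as continuous functions on $f(M)$. In this section constants may depend on $y_0$.

The first lemma is an extension theorem of Ohsawa--Takegoshi type at a possibly singular point of $Y$.

\begin{lem}\label{ot}
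For every $m\ge1$ there is a holomorphic function $\sigma_m$ on $M$ with $\sigma_m(y_0)=1$ and $\int_M|\sigma_m|^2e^{-m\phi}\Omega\le C$, where $C$ is independent of $m$.
\end{lem}
\begin{proof}
Let $\pi:\tilde X\to X$ be a log resolution of the ideal $f^*\mathfrak m_{y_0}$, with centers over $X_{y_0}$. Write the pull-back of this ideal as $\mathcal O(-\sum a_iE_i)$ with $a_i>0$, and write $K_{\tilde X/X}=\sum b_iE_i$. For an open set of small $\delta_i>0$, the class $\frac14\pi^*[\omega_0]-2\pi\sum\delta_i[E_i]$ is K\"ahler. So, for suitable norms on the defining sections $s_i$ of the $E_i$,
$$\Psi=\lambda_0\log|z|^2+\sum\delta_i\log|s_i|^2-C,\qquad\lambda_0=\min_i\frac{1+b_i-\delta_i}{a_i}>0,$$
satisfies $\Psi\le-1$ and $\ddb\Psi\ge-\frac14\omega_0$ on $M\setminus X_{y_0}$. We choose the $\delta_i$ so that the minimum is attained only at $i=1$. In local coordinates $w$ on $\tilde X$, the measure $e^{-\Psi}\Omega$ is then comparable to $\prod|w_i|^{-2c_i}$ times Lebesgue measure, with $c_1=1$ along $E_1$ and $c_i<1$ otherwise. In particular $e^{-\Psi}$ is not integrable near $X_{y_0}$.

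Let $\Sigma_N=\{-N-1<\Psi<-N\}$. We claim that
\begin{equation}\label{shell}
\limsup_{N\to\infty}\int_{\Sigma_N}e^{-m\phi-\Psi}\Omega\le C,\qquad C\text{ independent of }m.
\end{equation}
Charts that miss $E_1$ contribute nothing in the limit. In the other charts fix $w'=(w_2,\dots,w_n)$. The slice of $\Sigma_N$ lies in an annulus of bounded modulus, which shrinks to $w_1=0$ as $N\to\infty$. The function $\phi(\cdot,w')$ is bounded and subharmonic, and it vanishes at $0$. By upper semicontinuity and the sub-mean value inequality, the average of $|\phi|$ over this annulus tends to $0$. Dominated convergence in $w'$ proves \eqref{shell}.

We use the twisted $L^2$ estimate \cite[Proposition 3.1]{D00}, which says the following. Suppose a manifold carries a complete K\"ahler metric, a Hermitian line bundle on it has curvature $\Theta'$, and $\eta,\lambda$ are bounded positive smooth functions with
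$$\mathsf B=\eta\Theta'-\ddb\eta-\lambda^{-1}i\partial\eta\wedge\db\eta>0.$$
Then for each $\db$-closed $(n,1)$-form $\alpha$ with values in the bundle, there is $u$ with $\db u=\alpha$ and $\int(\eta+\lambda)^{-1}|u|^2\le2\int|\alpha|^2_{\mathsf B}$, provided the right side is finite.

The manifold $M\setminus f^{-1}(S\cup\{y_0\})$ carries a complete K\"ahler metric \cite{D82}. Give $-K_X$ the metric $e^{-m\phi-\Psi-\phi_\chi}\Omega$, whose curvature is $\omega_0+m\omega_Y+\ddb\Psi\ge\frac34\omega_0$. Let $b$ be a smooth convex function with $b(s)=s$ for $s\ge-N$, constant for $s\le-N-1$, and $b''\le2$. Put
$$w=-b(\Psi)\ge1,\qquad\eta=w+\log w,\qquad\lambda=(1+w)^2.$$
Then
$$\mathsf B=\eta\Theta'+(1+w^{-1})\big(b'\ddb\Psi+b''i\partial\Psi\wedge\db\Psi\big)\ge\tfrac14\omega_0+b''\,i\partial\Psi\wedge\db\Psi.$$
So we can solve $\db u=\db(b'(\Psi))$ with
$$\int(1+w)^{-2}|u|^2e^{-m\phi-\Psi}\Omega\le C\int_{\Sigma_N}e^{-m\phi-\Psi}\Omega.$$
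The function $\sigma_m=1-b'(\Psi)+u$ is holomorphic and square integrable, so it extends to $M$. Near $X_{y_0}$ the function $|\sigma_m-1|^2e^{-\Psi}$ is integrable, which forces $\sigma_m(y_0)=1$. Finally, $(1+w)^{-2}e^{-\Psi}\ge c$, and $1-b'(\Psi)\to0$ in $L^2$ as $N\to\infty$. Taking $N$ large, depending on $m$, proves the lemma.
\end{proof}

Let $m$ be large and $\e\le1/m$. Since $\Delta_\omega\phi_\e\le n$, every holomorphic function $\sigma$ satisfies $\Delta_\omega(|\sigma|^2e^{-m\phi_\e})\ge-mn|\sigma|^2e^{-m\phi_\e}$. If $|z(f(x))|<r_0/2$, then $B(x,m^{-1/2})\subset M$, because $\omega\ge c\chi$. For $\sigma$ holomorphic on this ball, (a) and (c) give
\begin{equation}\label{mv}
|\sigma|^2e^{-m\phi_\e}(x)\le Cm^n\int_{B(x,m^{-1/2})}|\sigma|^2e^{-m\phi_\e}\,dv.
\end{equation}
Apply this to $\sigma_m$ and let $\e\to0$. We get $\phi\ge m^{-1}\log|\sigma_m|^2-Cm^{-1}\log m$ on $Y^\circ$ near $y_0$. As $m$ is arbitrary and $\phi$ is upper semicontinuous,
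\begin{equation}\label{contin}
\phi(y)\to0\quad\text{as }y\to y_0,\ y\in Y^\circ.
\end{equation}

The next lemma is an estimate of Agmon type; compare \cite{Del}. Norms are those of $L^2(M,e^{-m\phi_\e}dv)$.

\begin{lem}\label{agmon}
Let $2\le m\le1/\e$, and let $\alpha$ be a $\db$-closed $L^2$ form of type $(0,1)$ on $M$. Then $\db u=\alpha$ has a solution with
$$\big\|e^{c\sqrt m\,d_\e(\cdot,\,\mathrm{supp}\,\alpha)}u\big\|\le C\|\alpha\|.$$
\end{lem}
\begin{proof}
By \eqref{ric},
$$m\,\ddb\phi_\e+\Ric(\omega)=(m-1)\omega+(1+\e-m\e)\omega_0\ge\tfrac m2\,\omega.$$
The Morrey--Kohn--H\"ormander inequality gives $\mathcal Q(\beta):=\|\db\beta\|^2+\|\db^*\beta\|^2\ge\frac m2\|\beta\|^2$ for all $(0,1)$-forms $\beta$ in the domain of $\mathcal Q$. Let $\beta$ solve the $\db$-Neumann problem $\Box\beta=\alpha$. Then $u=\db^*\beta$ solves $\db u=\alpha$. Put $w=c\sqrt m\,d_\e(\cdot,\mathrm{supp}\,\alpha)$, with $c$ so small that $|\db w|^2\le m/4$. Multiplication by Lipschitz functions preserves the domain of $\mathcal Q$, and
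$$\mathcal Q(e^w\beta)=\mathrm{Re}\langle\alpha,e^{2w}\beta\rangle+\big\||\db w|\,e^w\beta\big\|^2\le\|\alpha\|\,\|e^w\beta\|+\tfrac12\mathcal Q(e^w\beta).$$
Thus $\mathcal Q(e^w\beta)\le8\|\alpha\|^2/m$. The lemma follows from $\|e^wu\|\le\|\db^*(e^w\beta)\|+\frac12\sqrt m\,\|e^w\beta\|$.
\end{proof}

\begin{thm}\label{homeo}
The map $\hat Y\to Y$ is a homeomorphism.
\end{thm}
\begin{proof}
As $\hat Y$ is compact, we only need injectivity. If it fails over $y_0$, there are $\delta>0$ and sequences $y_j,y_j'\to y_0$ in $Y^\circ$ with $d_Y(y_j,y'_j)\ge6\delta$. Pick $x_j\in X_{y_j}$ and $x'_j\in X_{y'_j}$. Fix a large $m>\delta^{-2}$, to be specified below. By Theorem \ref{gh}, Lemma \ref{ot} and \eqref{contin}, for each large $j$ we can choose $\e\le1/m$ such that
$$d_\e(x_j,x'_j)\ge5\delta,\qquad\|\sigma_m\|\le C,\qquad|m\phi_\e|\le1\text{ at }x_j\text{ and }x'_j.$$
Let $\zeta$ equal $1$ on $B(x_j,2\delta)$ and vanish outside $B(x_j,3\delta)$, with $0\le\zeta\le1$ and $|\nabla\zeta|\le C/\delta$. Solve $\db u=\sigma_m\db\zeta$ by Lemma \ref{agmon}. Then $u$ is holomorphic on the $m^{-1/2}$-balls about $x_j$ and $x'_j$, and these balls are at distance at least $\delta$ from the support of $\db\zeta$. By \eqref{mv},
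$$|u(x_j)|^2+|u(x'_j)|^2\le C\delta^{-2}m^ne^{-c\delta\sqrt m}.$$
We fix $m$ so that the right side is at most $1/9$.

The holomorphic functions $F_j=\zeta\sigma_m-u$ satisfy $|F_j(x_j)-\sigma_m(y_j)|\le1/3$ and $|F_j(x'_j)|\le1/3$. They are bounded in $L^2(M,\Omega)$, since $m$ is fixed. So a subsequence converges locally uniformly to a holomorphic function $F$. The sequences $x_j$ and $x'_j$ accumulate on $X_{y_0}$, where $F$ is constant. Hence $|F(y_0)-1|\le1/3$ and $|F(y_0)|\le1/3$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Recall that $\omega(t)=t\omega_\e$ and $t=1-O(\e)$. Convergence as currents is Theorem \ref{pot}. We have
$$\omega_\e-\omega_Y=\e\bo+E(R^{-1}\cdot,R^{-1}\cdot),\qquad\frac{\omega(t)|_{X_y}}{1-t}-\bo_y=E|_{X_y},$$
so Theorem \ref{smooth} gives (i). Theorems \ref{gh} and \ref{homeo} give (iii) and the first half of (ii). Finally, every $x\in X$ is within $d_\e$-distance $\sqrt\e$ of a point $x^*\in\mathcal G^*_\e$. The $\chi$-distance from $f(x)$ to $f(x^*)$ is at most $C\sqrt\e$. Since $d_Y$ is uniformly continuous on $Y\times Y$, we have $d_Y(f(x),f(x^*))\to0$ uniformly in $x$. The second half of (ii) now follows from Theorem \ref{gh}.
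\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Suppose the lower limit $\Lambda$ is finite. Along a sequence $\e_j\to0$, choose maps $\Phi_j:(X,d_{\e_j})\to(Y,d_Y)$ with distortion at most $(2\Lambda+o(1))\sqrt{\e_j}$. By Theorem \ref{t1}(ii), a subsequence converges uniformly to $\iota\circ f$, where $\iota$ is an isometry of $Y$. Let $y$ lie in the dense open set $Y^\circ\cap\iota^{-1}(Y^\circ)$, and let $x\in X_y$. Multiply distances by $\e_j^{-1/2}$. By Theorem \ref{smooth}, $(X,x)$ then converges to $\mathbb R^{2k}\times(X_y,\bo_y)$, while $(Y,\Phi_j(x))$ converges to $\mathbb R^{2k}$.

Put $D=\diam(X_y,\bo_y)$. The first limit contains an isometric copy of $\mathbb R^{2k}\times[0,D]$, hence a Euclidean $2k$-sphere $\Sigma$ of diameter $D$. We thus obtain maps $\Sigma\to\mathbb R^{2k}$ with distortion at most $2\Lambda+o(1)$. Interpolating from a fine net changes each of them by at most $2\Lambda+o(1)$ and makes it continuous. By the Borsuk--Ulam theorem, the continuous map identifies two antipodal points. Hence $D\le6\Lambda$. By continuity this holds for all $y\in Y^\circ$.
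\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Now $\ell$ is bounded. Replace $L$ by $1$ in the definitions of $\kappa$, $\Phi_1$ and $U_1$ in the proof of Theorem \ref{pot}. Then $\Phi_1$ and $U_1/(1+\kappa)$ are global subsolutions up to a factor $e^{C\e}$, so $|\vp-\psi|\le C\e$. The proof of Theorem \ref{smooth} gives $\|E\|_{C^j}\le C_j\e$, which is the first claim. In particular
$$(1-C\e)\omega_Y\le\omega_\e\le(1+C\e)\omega_Y+C\e\omega_0.$$
Lifting a minimizing geodesic of $Y$ horizontally and continuing inside a fiber gives $|d_\e-f^*d_Y|\le C\sqrt\e$. The lower bound is Theorem \ref{t2}.
\end{proof}

\end{document}
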